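\documentclass[10pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\Ex}{\mathbb E}
\newcommand{\Pb}{\mathbb P}
\newcommand{\cL}{\mathcal L}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\tr}{\operatorname{Tr}}
\newcommand{\diag}{\operatorname{diag}}

\begin{document}

\title[]{A Band Matrix Model and a Random Differential Operator for Products of Ginibre Matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The squared singular values of a product of $M$ independent real, complex or quaternion Ginibre matrices are shown to have the same joint law as the eigenvalues of a product of $M+1$ bidiagonal matrices with independent $\chi^2$ entries. The model exists for every $\beta>0$, and for $M=1$ it is the Laguerre model of Silverstein and of Dumitriu and Edelman. The proof uses the isospectral flows of a Bogoyavlensky lattice. As a consequence the whole hard edge point process, for all $M$ and $\beta$, is the spectrum of a random differential operator of order $M+1$. The hard edge gap probability is characterised by a linear parabolic equation, and its large gap behaviour is determined. The equation is a quantisation of the isomonodromic system studied for $\beta=2$ by Strahov and by Witte and Forrester.
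\end{abstract}

\maketitle

\section{Introduction}

\subsection{Products of Ginibre matrices}
Fix $M\ge1$ and positive integers $N_0,\dots,N_M$ with $\nu_m:=N_m-N_0\ge0$, and write $N=N_0$. Take independent matrices $X(m)$ of size $N_m\times N_{m-1}$, whose entries are independent standard Gaussians with $\Ex|X(m)_{jk}|^2=1$. The entries are real, complex or quaternion according as $\beta=1,2$ or $4$. We are concerned with the eigenvalues $x_1<\dots<x_N$ of $Y^\dagger Y$, where $Y=X(M)\cdots X(1)$. Of particular interest is the hard edge limit, in which $N\to\infty$ with $M$ and the $\nu_m$ fixed and one observes $Nx_1,Nx_2,\dots$.

For $\beta=2$ the eigenvalues form a determinantal process \cite{AIK}, whose hard edge limit has the Meijer $G$-kernel \cite{KZ}. Strahov \cite{Str} expressed the gap probabilities through an isomonodromic Hamiltonian system. Witte and Forrester \cite{WF} reduced this system for $M=2$ to a scalar equation of order four, and used it to find the leading large gap behaviour. The finite $N$ system is treated in \cite{MF}, and large gap expansions for all $M$ are proved in \cite{CGS,CLM}.

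All of this rests on the determinantal structure, which comes from the Harish-Chandra--Itzykson--Zuber integral. The lack of such a formula is the recognised obstacle to local results for $\beta=1,4$ \cite{AI}. Symmetric functions provide a notion of product for general $\beta$ \cite{GM}, and finite $N$ densities for related real and quaternion products \cite{AS}.

\subsection{Sparse matrix models}
For a single factor there is a second approach, which treats all $\beta$ alike.

\begin{theorem}\cite{Sil,DE}\label{thm:DE}
For $M=1$ the eigenvalues of $Y^\dagger Y$ are distributed as those of $\beta^{-1}RR^T$. Here $R$ is $N\times N$ lower bidiagonal with independent entries $R_{aa}\sim\chi_{\beta(N+\nu_1+1-a)}$ and $R_{a+1,a}\sim\chi_{\beta(N-a)}$.
\end{theorem}

Following a proposal of Edelman and Sutton \cite{ES}, Ram\'irez and Rider found the continuum limit of this model.

\begin{theorem}\cite{RR}\label{thm:RR}
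For $\beta>0$ and $\nu_1>-1$, the smallest eigenvalues of $N\beta^{-1}RR^T$ converge jointly in law to those of $-e^{t+W}\frac{d}{dt}e^{-W}\frac{d}{dt}$ on $(0,\infty)$, with a Dirichlet condition at $0$ and a Neumann condition at $\infty$. Here $W(t)=\nu_1t+2\beta^{-1/2}B(t)$ and $B$ is a standard Brownian motion.
\end{theorem}

Theorem \ref{thm:DE} is proved by Householder reduction. For $M\ge2$ each intermediate space receives new vectors from both of its neighbours, and that reduction no longer produces a bounded bandwidth. We know of no earlier sparse model for $M\ge2$, for any $\beta$. Our main result is that one exists if symmetry of the matrix is given up.

Let $\beta>0$, $\nu_0=0$ and $\nu_1,\dots,\nu_M>-1$. Take independent variables
\[
\gamma_{m,a}\sim\beta^{-1}\chi^2_{\beta(N+\nu_m+1-a)}\quad(1\le m\le M,\ 1\le a\le N),\qquad
\gamma_{0,a}\sim\beta^{-1}\chi^2_{\beta(N-a)}\quad(1\le a<N),
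\]
and put
\begin{equation}\label{H}
H=L_1\cdots L_MU,\qquad
L_m=\begin{pmatrix}\gamma_{m,1}\\1&\gamma_{m,2}\\&\ddots&\ddots\\&&1&\gamma_{m,N}\end{pmatrix},\qquad
U=\begin{pmatrix}1&\gamma_{0,1}\\&1&\ddots\\&&\ddots&\gamma_{0,N-1}\\&&&1\end{pmatrix}.
\end{equation}

\begin{theorem}\label{thm:main}
For $\beta=1,2,4$, all $M,N\ge1$ and all integers $\nu_m\ge0$, the eigenvalues of $Y^\dagger Y$ have the same joint law as the eigenvalues of $H$.
\end{theorem}

Several ingredients have appeared before. When the $\gamma$'s are replaced by their means, \eqref{H} corresponds to the branched continued fraction for ${}_{M+1}F_0$ of P\'etr\'eolle, Sokal and Zhu \cite{PSZ}. The flows in the proof are those of a Bogoyavlensky lattice \cite{Bog}, and they act on spectral weights as in Moser's solution of the Toda lattice \cite{Mos}. Lax matrices of such lattices with identically distributed gamma entries were studied in \cite{GGGM}. The idea of characterising a sparse model by Dirichlet spectral weights comes from \cite{DE}.

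\subsection{Plan of the paper}
Section \ref{sec:finite} proves Theorem \ref{thm:main}, and shows that for general $\beta$ the model obeys the multiplication rule of \cite{GM}. Section \ref{sec:hard} treats the hard edge for all $M\ge1$ and $\beta>0$. In Theorem \ref{thm:op} the limiting process is identified with the spectrum of
\begin{equation}\label{op}
-\Big(\frac d{dt}+W_1'\Big)\cdots\Big(\frac d{dt}+W_M'\Big)e^{t}\frac d{dt},\qquad
W_m(t)=\nu_mt+\sqrt{2/\beta}\,\big(B_m(t)-B_0(t)\big),
\end{equation}
where $B_0,\dots,B_M$ are independent standard Brownian motions. The same theorem counts eigenvalues by the zeros of a diffusion. Theorem \ref{thm:pde} characterises the gap probability by a linear equation in $s$ and $M$ further variables, and Theorem \ref{thm:gap} gives its behaviour for large gaps. We finish by showing that the classical limit of this equation is the isomonodromic system of \cite{Str,WF}.

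\section{Finite $N$ Theory}\label{sec:finite}

\subsection{Spectral variables}
Write $\theta=\beta/2$. A nonsingular matrix is oscillatory if all its minors are non-negative and the entries adjacent to the diagonal are positive. By the Gantmacher--Krein theorem \cite[Ch.~II]{GK}, its eigenvalues are positive and simple. They are strictly interlaced by those of the submatrix obtained by deleting the first row and column, and likewise the last.

The Cauchy--Binet formula shows that $H$ is oscillatory. So is its leading $a\times a$ corner $H_a$, which is the product of the corners of the factors. From now on $x_1<\dots<x_N$ are the eigenvalues of $H$. Define weights by
\begin{equation}\label{w}
\big((\zeta-H)^{-1}\big)_{11}=\sum_{i=1}^N\frac{w_i}{\zeta-x_i}.
\end{equation}
Then $\sum_iw_i=1$, and interlacing gives $w_i>0$. The key fact is the following.

\begin{proposition}\label{prop:dir}
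For every $\beta>0$ the vector $w$ is independent of $x$, and has the Dirichlet distribution with density proportional to $\prod_iw_i^{\theta-1}$.
\end{proposition}

For $M\ge2$ the pair $(x,w)$ has fewer coordinates than there are variables $\gamma$, so the change of variables used in \cite{DE} is not available. Instead we construct flows that fix $x$ and move $w$.

\subsection{Isospectral flows}
Let $n=(M+1)N$ and list the variables in the order
\[
(g_1,\dots,g_{n-1})=(\gamma_{1,1},\dots,\gamma_{M,1},\gamma_{0,1},\gamma_{1,2},\dots,\gamma_{M,2},\gamma_{0,2},\dots,\gamma_{M,N}).
\]
Their joint law is proportional to
\begin{equation}\label{law}
\prod_{k=1}^{n-1}g_k^{p_k}e^{-\theta g_k}\frac{dg_k}{g_k},\qquad p_{(M+1)l+m}=\theta(N+\nu_m-l)\quad(0\le m\le M).
\end{equation}
The same formula defines $p_0=\theta N$ and $p_n=0$. We also put $g_0=g_n=0$.

Consider $n\times n$ matrices with indices $0,\dots,n-1$. Let $J$ and $G$ have the entries $J_{k,k-1}=1$ and $G_{k-1,k}=g_k$, and no others, and set
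\[
\cL=G+J^M .
\]
Group the indices by their residues modulo $M+1$. The only nonzero blocks of $\cL$ are then $L_m$ in position $(m-1,m)$ and $U$ in position $(M,0)$. Hence $\cL^{M+1}$ is block diagonal. Its first block is $H$, and the others are cyclic rearrangements of the product \eqref{H}.

\begin{lemma}\label{lem:flow}
Fix $r\ge1$. Let $\cB=\cL^{(M+1)r}$ and $b_k=\cB_{kk}$, and consider the flow
\begin{equation}\label{flow}
\dot g_k=g_k(b_k-b_{k-1}),\qquad1\le k\le n-1,
\end{equation}
on the positive orthant.
\begin{enumerate}
\item[(a)] The $x_i$ are constant, and $\dot w_i=w_i(x_i^r-b_0)$ with $b_0=\sum_jw_jx_j^r$.
\item[(b)] The sum $\sum_kg_k$ is constant, and the flow exists for all time.
\item[(c)] The measure $\prod_kdg_k/g_k$ is invariant.
\item[(d)] The ratio $\prod_kg_k^{p_k}\big/\prod_iw_i^\theta$ is constant.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Write $\cB=\cB_>+\cB_\le$, with $\cB_>$ the strictly upper triangular part. Since $\cB_{ij}=0$ unless $M+1$ divides $j-i$, the matrix $[\cB_>,\cL]$ is supported on $j-i\ge1$. It equals $-[\cB_\le,\cL]$, which is supported on $j-i\le1$ and has $(k-1,k)$ entry $g_k(b_k-b_{k-1})$. Thus \eqref{flow} is the Lax equation $\dot\cL=[\cB_>,\cL]$, and the spectrum is constant.

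For $\mathcal C=\cL^{(M+1)l}$ we have $\mathcal C_{00}=\sum_iw_ix_i^l$ and
\[
\dot{\mathcal C}_{00}=[\cB_>,\mathcal C]_{00}=(\cB\mathcal C)_{00}-b_0\mathcal C_{00}=\sum_iw_i(x_i^r-b_0)x_i^l .
\]
This holds for all $l\ge0$ and the $x_i$ are distinct, which gives the formula for $\dot w_i$.

(b) We have $[\cL,J]=[G,J]=\diag(g_{k+1}-g_k)$. Since $\cB$ commutes with $\cL$,
\[
\sum_k\dot g_k=\sum_{k=0}^{n-1}b_k(g_k-g_{k+1})=-\tr\big(\cB[\cL,J]\big)=0 .
\]
So the $g_k$ stay bounded, and by \eqref{flow} so do the derivatives of the $\log g_k$.

(c) Conjugation by $\diag(1,g_1,g_1g_2,\dots)$ leaves the $b_k$ unchanged. It turns $\cL$ into the matrix $\tilde\cL$ with ones on the superdiagonal and $\tilde\cL_{l+M,l}=\alpha_l:=g_{l+1}\cdots g_{l+M}$ for $0\le l\le n-1-M$. Put $D_l=\alpha_l\,\partial/\partial\alpha_l$ for these $l$, and $D_l=0$ for other integers $l$.

With $q=(M+1)r$, the function $\Phi=q^{-1}\tr\tilde\cL^q$ is a polynomial in the $\alpha_l$, and $D_l\Phi=\alpha_l(\tilde\cL^{q-1})_{l,l+M}$. Computing $b_k$ from $\tilde\cL^{q-1}\tilde\cL$, and $b_{k-1}$ from $\tilde\cL\tilde\cL^{q-1}$, gives
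\[
b_k=(\tilde\cL^{q-1})_{k,k-1}+D_k\Phi,\qquad b_{k-1}=(\tilde\cL^{q-1})_{k,k-1}+D_{k-M-1}\Phi .
\]
On functions of $\alpha$ we have $g_k\,\partial/\partial g_k=\sum_{i=1}^MD_{k-i}$. The divergence of \eqref{flow} in the coordinates $\log g_k$ is therefore
\[
\sum_{k\in\mathbb Z}\sum_{i=1}^MD_{k-i}\big(D_k-D_{k-M-1}\big)\Phi .
\]
It vanishes, since each of the two terms sums to $\sum_l\sum_{i=1}^MD_lD_{l+i}\Phi$.

(d) The differences $p_k-p_{k+1}$ have period $M+1$ in $k$, and their sum over a period is $\theta$. The sum of the $b_k$ over any residue class is $\tr H^r$. Hence
\[
\frac d{dt}\sum_{k=1}^{n-1}p_k\log g_k=\sum_{k=0}^{n-1}(p_k-p_{k+1})b_k-p_0b_0=\theta\big(\tr H^r-Nb_0\big).
\]
By (a) this is the derivative of $\theta\sum_i\log w_i$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:dir}]
By (b), (c) and (d), each flow preserves the measure \eqref{law} multiplied by $\prod_iw_i^{-\theta}$. Run the flows $r=1,\dots,N-1$ in succession, for times $t_1,\dots,t_{N-1}$. By (a), this fixes $x$ and translates the coordinates $\log(w_i/w_N)$, $i<N$, by $\sum_rt_r(x_i^r-x_N^r)$. Since the $x_i$ are distinct, this translation is an invertible linear function of $(t_r)$.

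Disintegrate with respect to $x$ and take the $t_r$ rational. For almost every $x$, the locally finite measure $\prod_iw_i^{-\theta}\,\Pb(dw\,|\,x)$ is then invariant under a dense group of translations. It is therefore a multiple of Lebesgue measure in these coordinates, that is, of $\prod_iw_i^{-1}\,dw_1\cdots dw_{N-1}$.
\end{proof}

\subsection{Identification with the product}
Let $H'$ be the Schur complement of the entry $H_{11}$ in $H$. The $L_m$ are lower triangular and $U$ is upper triangular, so $H'$ is the product of the trailing $(N-1)\times(N-1)$ corners of the factors. Thus $H'$ is the model \eqref{H} of size $N-1$, with the same $\nu_m$, and it is independent of $H_{11}=\gamma_{1,1}\cdots\gamma_{M,1}$.

With $e$ the first basis vector, $H-Hee^TH/H_{11}=0\oplus H'$. The formula for the determinant of a rank one perturbation, together with \eqref{w}, gives
\begin{equation}\label{schur}
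H_{11}=\sum_iw_ix_i,\qquad H_{11}\frac{\det(\zeta-H')}{\det(\zeta-H)}=\sum_i\frac{w_ix_i}{\zeta-x_i}.
\end{equation}

For a positive definite matrix $X$, let $d_1(X),\dots,d_N(X)$ be the squares of the diagonal entries of its Cholesky factor. Thus $d_1=X_{11}$, and $d_2,\dots,d_N$ are the corresponding quantities for the Schur complement $X'$. Let $\mathcal U_N$ be the orthogonal, unitary or compact symplectic group, for $\beta=1,2,4$ respectively.

We use the uniqueness theorem for the spherical transform \cite{Gan}, \cite[Ch.~IV]{Hel}. It states that the law of a positive definite random matrix $X$, invariant under conjugation by $\mathcal U_N$, is determined by the function
\[
y\in\mathbb R^N\ \longmapsto\ \Ex\prod_{a=1}^Nd_a(X)^{iy_a+\beta(2a-N-1)/4}.
\]
In particular it is determined by the joint law of the $d_a(X)$.

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $X=Q\diag(x)Q^\dagger$, with $Q$ Haar distributed on $\mathcal U_N$ and independent of $H$. We claim that
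\begin{equation}\label{pivots}
\big(d_a(X)\big)_{a\le N}\ \overset{\rm law}{=}\ \big(\gamma_{1,a}\cdots\gamma_{M,a}\big)_{a\le N}.
\end{equation}
This is trivial for $N=1$. In general, the weights $|Q_{1i}|^2$ are Dirichlet with parameter $\theta$ and independent of $x$. They determine $X_{11}$ and the spectrum of $X'$ by the same formulae \eqref{schur}. (The phases of the $Q_{1i}$ can be removed, so this is a real computation even for $\beta=4$.) By Proposition \ref{prop:dir}, $(X_{11},\operatorname{spec}X')$ has the law of $(H_{11},\operatorname{spec}H')$.

Conjugation by $1\oplus\mathcal U_{N-1}$ preserves the law of $X$, fixes $X_{11}$ and conjugates $X'$. So $X'$ is independent of $X_{11}$, and has the law of the matrix $X$ for size $N-1$. The claim follows by induction.

Now perform QR decompositions $X(1)=Q_1R_1$ and $X(m)Q_{m-1}=Q_mR_m$, with each $R_m$ of size $N\times N$. The matrices $X(m)Q_{m-1}$ are independent Gaussian matrices of size $N_m\times N$. Hence the $(R_m)_{aa}^2$ are independent, with the laws of the $\gamma_{m,a}$. Since $Y=Q_MR_M\cdots R_1$, the variables $d_a(Y^\dagger Y)$ also have the law \eqref{pivots}. Both $X$ and $Y^\dagger Y$ are invariant under conjugation, so they have the same law.
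\end{proof}

\begin{remark}
For $N=2$ the theorem can be checked directly. Given the diagonal entries, $(R_M\cdots R_1)_{12}$ is Gaussian with variance $\sum_m\prod_{k<m}\gamma_{k,2}\prod_{k>m}\gamma_{k,1}=(L_1\cdots L_M)_{21}$. So the trace and determinant of $Y^\dagger Y$ have the same joint law as those of $H$.
\end{remark}

For general $\beta$, let $\hat P_\kappa$ be the Jack polynomial with parameter $1/\theta$, normalised to equal $1$ at $(1,\dots,1)$. The $\beta$-multiplication of \cite{GM} is defined by the rule that averages of $\hat P_\kappa$ multiply. The model \eqref{H} obeys this rule.

\begin{corollary}
For all $\beta>0$ and all partitions $\kappa$ with at most $N$ parts,
\[
\Ex\,\hat P_\kappa(x)=\prod_{m=1}^M\prod_{a=1}^N\theta^{-\kappa_a}\big(\theta(N+\nu_m+1-a)\big)_{\kappa_a}.
\]
\end{corollary}

\begin{proof}
Let $y$ be fixed, let $w$ be Dirichlet with parameter $\theta$, and let $y'$ be the $N-1$ zeros of $\sum_iw_i/(\zeta-y_i)$. Then $\Ex\hat P_\pi(y')=\hat P_\pi(y)$ for every partition $\pi$ with fewer than $N$ parts. This is the integral formula of \cite{OO}, combined with the Dixon--Anderson density \cite[Ch.~4]{For}.

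By \eqref{schur} it applies with $y=1/x$ and $y'=1/x'$, where $x'=\operatorname{spec}H'$. Take $\pi=(\kappa_1-\kappa_N,\dots,\kappa_1-\kappa_2)$. Then
\[
\hat P_\kappa(x)=(\det H)^{\kappa_1}\hat P_\pi(1/x),\qquad
\hat P_{(\kappa_2,\dots,\kappa_N)}(x')=(\det H')^{\kappa_1}\hat P_\pi(1/x').
\]
As $\det H=H_{11}\det H'$, we obtain $\Ex\hat P_\kappa(x)=\Ex H_{11}^{\kappa_1}\cdot\Ex\hat P_{(\kappa_2,\dots,\kappa_N)}(x')$. Induction on $N$ completes the proof.
\end{proof}

\section{Theory at the Hard Edge}\label{sec:hard}

Throughout this section $\beta>0$ and $\nu_1,\dots,\nu_M>-1$ are fixed, and $\sigma=\sqrt{2/\beta}$. By Theorem \ref{thm:main}, the results include the real, complex and quaternion products.

\subsection{The random operator}
With $W_m$ as in \eqref{op}, $\lambda\in\mathbb C$ and initial data $z=(z_0,\dots,z_M)$, consider the system
\begin{equation}\label{sys}
\begin{aligned}
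\psi_0(t)&=z_0-\lambda\int_0^te^{-u}\psi_M(u)\,du,\\
\psi_m(t)&=z_me^{-W_m(t)}+\int_0^te^{W_m(u)-W_m(t)}\psi_{m-1}(u)\,du,\qquad1\le m\le M .
\end{aligned}
\end{equation}
Formally $\psi_{m-1}=\psi_m'+W_m'\psi_m$ and $\lambda\psi_M=-e^t\psi_0'$. So \eqref{sys} gives a meaning to the eigenvalue equation for the operator \eqref{op}. The boundary conditions are $\psi_1(0)=\dots=\psi_M(0)=0$ and $\psi_0(\infty)=0$. Unless stated otherwise we therefore take $z=(1,0,\dots,0)$, and the eigenvalues are the zeros of
\[
F(\lambda):=\psi_0(\infty;\lambda).
\]
For $M=1$, the function $e^{W_1}\psi_1$ solves the eigenvalue equation of Theorem \ref{thm:RR}.

Put $\nu_*=\max(0,-\nu_1,\dots,-\nu_M)<1$, and fix $\epsilon>0$ with $\delta:=1-\nu_*-3M\epsilon>0$.

\begin{lemma}\label{lem:bound}
Almost surely the following hold. For all $\lambda$ and $z$, locally uniformly, $\psi_m(t)=O(e^{(1-\delta)t})$ and $\psi_0(t)$ converges as $t\to\infty$. The function $F$ is entire, has order at most $1/(M+1)$, and is not a polynomial.
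\end{lemma}

\begin{proof}
Here $C$ denotes finite random constants. Almost surely $|W_m(t)-\nu_mt|\le C+\epsilon t$, so
\begin{equation}\label{ker}
e^{W_m(u)-W_m(t)}\le Ce^{\nu_*(t-u)+2\epsilon t},\qquad0\le u\le t .
\end{equation}
Let $Z_1,\dots,Z_M$ solve the second line of \eqref{sys} with $\psi_0\equiv1$ and all $z_m=1$. By induction $Z_m(t)\le Ce^{(\nu_*+3m\epsilon)t}$. Also
\begin{equation}\label{Z}
|\psi_m(t)|\le Z_m(t)\max\Big(|z_1|,\dots,|z_M|,\ \sup_{u\le t}|\psi_0(u)|\Big).
\end{equation}
Since $e^{-t}Z_M(t)\le Ce^{-\delta t}$, Gronwall's inequality bounds $\psi_0$. This proves the first assertion, and shows that $F$ is entire.

Iterating \eqref{sys} gives $F(\lambda)=\sum_k(-\lambda)^kF_k$. Here $F_k>0$ is an integral over $0<u_1<\dots<u_{(M+1)k}$, with one factor for each consecutive block of $M+1$ variables. For the first block the factor is
\[
e^{-u_{M+1}}\prod_{m=1}^Me^{W_m(u_m)-W_m(u_{m+1})}\le Ce^{-\delta u_{M+1}}\le C\prod_{i=1}^{M+1}e^{-\delta u_i/(M+1)},
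\]
and the others have the same form. Hence $0<F_k\le C^k/((M+1)k)!$.
\end{proof}

The next lemma is an elementary instance of the theory of cyclic feedback systems \cite{MS}.

\begin{lemma}\label{lem:zero}
Let $\lambda>0$, $z_0>0$ and $z_1,\dots,z_M\ge0$, and let $\tau\le\infty$ be the first zero of $\psi_0$. Then $\psi_1,\dots,\psi_M$ are positive at all finite times in $(0,\tau]$. Moreover $\psi_M\ne0$ at every zero of $\psi_0$, so that all zeros of $\psi_0$ are simple.
\end{lemma}

\begin{proof}
With $W_0=0$, the functions $\varphi_m=e^{W_m}\psi_m$ satisfy $\varphi_0'=-c_0\varphi_M$ and $\varphi_m'=c_m\varphi_{m-1}$, where the $c_m$ are positive and continuous. While $\varphi_0>0$ the other components are increasing and positive. This is the first assertion.

If $\tau<\infty$, then from time $\tau$ the vector $(\varphi_1,\dots,\varphi_M,-\varphi_0)$ solves a system of the same form, with initial data of the same kind. By induction the components vanish one at a time, in cyclic order. These times cannot accumulate at a finite point, since the whole vector would vanish there.
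\end{proof}

\begin{theorem}\label{thm:op}
Almost surely $F(\lambda)=\prod_{k\ge1}(1-\lambda/\Lambda_k)$, with infinitely many zeros $0<\Lambda_1\le\Lambda_2\le\cdots$.
\begin{enumerate}
\item[(a)] For every $k$, the vector $(Nx_1,\dots,Nx_k)$ converges in law to $(\Lambda_1,\dots,\Lambda_k)$ as $N\to\infty$.
\item[(b)] Almost surely, for every $s>0$ with $F(s)\ne0$, the number of $\Lambda_k$ in $(0,s)$ equals the number of zeros of $t\mapsto\psi_0(t;s)$ in $(0,\infty)$.
\end{enumerate}
\end{theorem}

\begin{proof}
\emph{The discrete system.} Write $Hv=(\lambda/N)v$ as $v^{(0)}=v$, $L_mv^{(m)}=v^{(m-1)}$ and $Uv=(\lambda/N)v^{(M)}$. Substitute $v^{(m)}_a=(-1)^{a-1}\psi_m^a/(\gamma_{0,1}\cdots\gamma_{0,a-1})$. The equations become
\[
\psi_0^{a+1}=\psi_0^a-\frac\lambda N\psi_M^a,\qquad
\gamma_{m,a}\psi_m^a=\gamma_{0,a-1}\psi_m^{a-1}+\psi_{m-1}^a\quad(1\le m\le M),
\]
where $\psi_m^0=0$, together with the condition $\psi_0^{N+1}=0$. Normalise by $\psi_0^1=1$. Then $\psi_0^{a+1}$ is a polynomial in $\lambda$ of degree $a$, equal to $1$ at $\lambda=0$, and it vanishes at the $a$ distinct eigenvalues of $NH_a$. Therefore
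\begin{equation}\label{char}
\psi_0^{a+1}=\det\big(1-\lambda(NH_a)^{-1}\big).
\end{equation}
Solving the second recursion gives
\begin{equation}\label{disc}
\psi_m^a=\sum_{b\le a}e^{W_m^b-W_m^a}\,\frac{\psi_{m-1}^b}{\gamma_{m,b}},\qquad
W_m^a=\sum_{l=2}^a\log\frac{\gamma_{m,l}}{\gamma_{0,l-1}} .
\end{equation}

\emph{Convergence of the coefficients.} Put $j=N+1-a$, and attach to the index $a$ the time $t_a=\log(N/j)$. The increments of the vector $(W_m^a)_m$ are independent. Up to errors $O(j^{-2})$, they have means $\nu_m/j$ and covariances $\sigma^2(1+\delta_{mm'})/j$, and their fourth central moments are $O(j^{-2})$. By the invariance principle $(W_m^a)_m$, as a function of $t_a$, converges in law to $(W_m)_m$ on compact time intervals. On such intervals also $\max_a|\gamma_{m,a}/j-1|\to0$ in probability.

In addition the random variables
\[
C_N=\max_{a,\,m\ge1}\big(|W_m^a-\nu_mt_a|-\epsilon t_a\big)_++\max_{a,\,m\ge1}\frac j{\gamma_{m,a}}
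\]
are tight. For the first term, note that $W_m^a$ has mean $\nu_mt_a+O(1)$ and variance $O(1+t_a)$. Kolmogorov's inequality on the ranges $t_a\le2^k$ bounds the probability that this term exceeds a large number $A$ by a constant times $\sum_k2^k/(A+\epsilon2^k)^2$, which tends to $0$ as $A\to\infty$. For the second term, the law of $\gamma_{m,a}$ depends only on $j$ and $m$, and $\Pb(\gamma_{m,a}<j/2)$ is summable in $j$.

By Skorokhod's theorem, along a subsequence of any given sequence we may assume that these convergences hold almost surely and that $\sup_NC_N<\infty$. It suffices to argue under this coupling.

\emph{Convergence of the solutions.} We have $1/N=e^{-t_a}/j$ and $t_{a+1}-t_a=1/j+O(j^{-2})$. So on $[0,T]$ the recursion for $e^{W_m^a}\psi_m^a$ is a difference scheme for the linear system in the proof of Lemma \ref{lem:zero}, and its coefficients converge uniformly. Hence $\psi_m^a-\psi_m(t_a)\to0$, uniformly for $t_a\le T$ and bounded $\lambda$.

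The bound \eqref{ker} holds for the $W_m^a$ uniformly in $N$, and $\sum_{b\le a}1/\gamma_{m,b}\le C(1+t_a)$. As in Lemma \ref{lem:bound}, \eqref{disc} then gives
\[
|\psi_M^a|\le C(N/j)^{1-\delta}\max_{b\le a}|\psi_0^b| .
\]
Now $N^{-1}\sum_{j\le Ne^{-T}}(N/j)^{1-\delta}\le\delta^{-1}e^{-\delta T}$. The discrete Gronwall inequality therefore bounds $\psi_0^a$ uniformly, and shows that it varies by $O(e^{-\delta T})$ after time $T$. So the convergence of $\psi_0^a$ is uniform over all times. In particular, by \eqref{char},
\[
\prod_{i=1}^N\Big(1-\frac\lambda{Nx_i}\Big)\longrightarrow F(\lambda)
\]
locally uniformly. By Hurwitz's theorem the zeros of $F$ are positive and are the limits of the $Nx_i$. Lemma \ref{lem:bound} and Hadamard's theorem give the product formula and show that there are infinitely many zeros. This proves (a).

\emph{Counting.} Let $F(s)\neq0$. The spectra of consecutive corners $H_a$ interlace strictly, so \eqref{char} is a Sturm sequence. For large $N$, the number of $Nx_i$ below $s$ thus equals the number of sign changes in $\psi_0^1,\dots,\psi_0^{N+1}$ at $\lambda=s$.

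By Lemma \ref{lem:zero} and $\psi_0(\infty)\ne0$, the function $\psi_0$ has finitely many zeros, and $\psi_M\neq0$ at each. For large $N$ the sequence $\psi_0^a$ is therefore strictly monotone near each zero, and changes sign there exactly once. Away from the zeros it has the sign of $\psi_0$. Letting $N\to\infty$ proves (b).
\end{proof}

The same Brownian motions serve for all $s$ in (b). It therefore describes the joint law of the numbers of points in any finite collection of intervals.

\subsection{The equation for the gap probability}
Define the hard edge gap probability by $E_\beta(s)=\Pb(\Lambda_1>s)$.

\begin{theorem}\label{thm:pde}
There is exactly one bounded smooth function $\cE(s,z)$ on $s>0$, $z\in(0,\infty)^{M+1}$ which satisfies
\begin{equation}\label{pde}
s\frac{\partial\cE}{\partial s}=\sum_{m=0}^M\Big(\frac1\beta z_m^2\frac{\partial^2\cE}{\partial z_m^2}+(z_{m-1}-\nu_mz_m)\frac{\partial\cE}{\partial z_m}\Big),\qquad z_{-1}:=-sz_M,
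\end{equation}
and the following boundary conditions.
\begin{enumerate}
\item[(i)] $\cE\to0$ as $(s,z)$ tends to a point with $z_0=0$ and $s,z_1,\dots,z_M>0$.
\item[(ii)] $\cE\to1$ as $s\max_{0\le m\le M}(z_m/z_0)\to0$.
\end{enumerate}
This function is homogeneous of degree zero in $z$, and
\[
\lim_{N\to\infty}\Pb(Nx_1>s)=E_\beta(s)=\lim_{z\to(1,0,\dots,0)}\cE(s,z).
\]
\end{theorem}

\begin{proof}
Solve \eqref{sys} with $\lambda=s$ and initial data $z$, and put $\hat\psi_m=e^{-\sigma B_0(t)-t/\beta}\psi_m$. By It\^o's formula,
\begin{equation}\label{sde}
d\hat\psi_m=(\hat\psi_{m-1}-\nu_m\hat\psi_m)\,dt-\sigma\hat\psi_m\,dB_m\quad(0\le m\le M),\qquad\hat\psi_{-1}:=-se^{-t}\hat\psi_M .
\end{equation}
So $(se^{-t},\hat\psi(t))$ is a Markov process, and \eqref{pde} says that its generator annihilates $\cE$. By Lemma \ref{lem:zero}, $\tau$ is its exit time from the open orthant. Define
\[
\cE(s,z)=\Pb\big(\tau=\infty,\ \psi_0(\infty)>0\big),\qquad\cE^+(s,z)=\Pb(\tau=\infty).
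\]
Both are homogeneous of degree zero. On any small cylinder in the domain, the strong Markov property represents each of them as an average of bounded boundary values. The equation is uniformly parabolic there, with smooth coefficients. Hence both functions are smooth solutions of \eqref{pde}.

For fixed $z$, the value $\psi_0(\infty)$ is an entire function of $s$, equal to $z_0$ at $s=0$. By Fubini's theorem $\Pb(\psi_0(\infty)=0)=0$ for almost every $s$. By continuity, $\cE=\cE^+$ everywhere.

If $z_0=0$ and $z_M>0$, then $\psi_0$ becomes negative at once. Continuous dependence on $(s,z)$ gives (i). Before time $\tau$ we have $0<\psi_0\le z_0$, so \eqref{Z} yields
\[
\psi_0(t)\ge z_0-s\max_mz_m\int_0^\infty e^{-u}Z_M(u)\,du .
\]
The integral is almost surely finite, which gives (ii).

Let $f$ be any bounded solution with (i) and (ii). Then $f(se^{-t},\hat\psi(t))$ is a bounded local martingale on $[0,\tau)$. If $\tau<\infty$, it tends to $0$ by (i) and Lemma \ref{lem:zero}. If $\tau=\infty$, then almost surely $\psi_0(\infty)>0$ and $e^{-t}\psi_m(t)\to0$, so it tends to $1$ by (ii). Thus $f=\cE$.

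Finally take $z=(1,0,\dots,0)$. On $\{\tau>1\}$ the process lies in the open orthant at time $1$. The Markov property and $\cE=\cE^+$ then show that $\{\tau=\infty,\ F(s)=0\}$ is a null event. So almost surely either $\psi_0$ takes a negative value, or $\inf_t\psi_0>0$. By Lemma \ref{lem:bound}, both alternatives persist under small changes of $z$. By Theorem \ref{thm:op}(b), the second is the event $\{\Lambda_1>s\}$. This gives the second equality in the statement.

If $\Lambda_1=s$, then $\psi_0(\cdot\,;s')>0$ for all $s'<s$. Hence $\psi_0(\cdot\,;s)\ge0$, so $\tau=\infty$ by Lemma \ref{lem:zero}, while $F(s)=0$. Thus $\Pb(\Lambda_1=s)=0$, and the first equality follows from Theorem \ref{thm:op}(a).
\end{proof}

\begin{remark}
For $M=1$ this is, after a change of variables, the equation of \cite{RR2,Rum}. For example, when $\nu_1=2/\beta-1$ one verifies that $\cE=\exp(-\frac\beta2s(1+z_1/z_0))$. This recovers the known law $E_\beta(s)=e^{-\beta s/2}$.
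\end{remark}

\subsection{Behaviour as $s\to\infty$}

\begin{theorem}\label{thm:gap}
For all $M\ge1$ and $\beta>0$, as $s\to\infty$,
\[
\log E_\beta(s)=-\frac\beta8(M+1)^2M^{\frac{1-M}{1+M}}\,s^{\frac2{M+1}}+O\big(s^{\frac1{M+1}}\big).
\]
\end{theorem}

For $\beta=M=2$ the coefficient is $9\cdot2^{-7/3}$, as found in \cite{WF}. Further terms are known for $\beta=2$ \cite{CGS,CLM}, and for $M=1$ \cite{RRZ}. We do not determine them in general. The change of measure in the lower bound follows the approach of \cite{RRZ}.

\begin{proof}
In this proof constants $C$ are deterministic and independent of $s$. Put
\[
\mu(t)=(Mse^{-t})^{1/(M+1)},\qquad K=\mu(0),\qquad I=\int_0^\infty\mu^2\,dt=\tfrac12(M+1)K^2 .
\]
The assertion is that $\log E_\beta(s)=-\frac{M+1}{2\sigma^2M}I+O(K)$. For $0<t<\tau$ define $\rho_0,\dots,\rho_M$ by
\[
\mu e^{\rho_m}=\frac{\psi_{m-1}}{\psi_m}\quad(1\le m\le M),\qquad\mu e^{\rho_0}=Mse^{-t}\frac{\psi_M}{\psi_0}.
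\]
Then $\sum_{m=0}^M\rho_m=0$.

\emph{Upper bound.} Suppose that $\Lambda_1>s$, so that $\tau=\infty$ and $\psi_0(\infty)>0$. Let $W=\sum_{m=1}^MW_m$ and
\[
u=\sum_{m=1}^M\log\frac{\psi_m}{\psi_0}=-\sum_{m=1}^M(M+1-m)(\rho_m+\log\mu).
\]
By \eqref{sys}, $(u+W)'=\mu\sum_{m=0}^Me^{\rho_m}$. Multiply by $f(t)=\mu(t)\min(Kt,1)$ and integrate by parts. The boundary term at $0$ vanishes because $u=O(|\log t|)$. At infinity $u$ is bounded above by a linear function. Hence
\[
\int_0^\infty f\,dW\ge\liminf_{T\to\infty}\int_0^T\Big(f\mu\sum_{m=0}^Me^{\rho_m}+f'u\Big)dt .
\]
Let $\rho=\max_m\rho_m\ge0$. Then $|\rho_m|\le M\rho$ and $\sum_me^{\rho_m}\ge M+1+(e^\rho-1-\rho)$. For positive $a,b$ we have $b(e^\rho-1-\rho)-a\rho\ge-a\log(1+a/b)$. So the integrand is at least
\[
(M+1)f\mu-\tfrac12M(M+1)f'\log\mu-C|f'|\log\Big(1+\frac{C|f'|}{f\mu}\Big).
\]
We integrate the three terms in turn. First, $\int f\mu=I+O(K)$. Second, $\int f'\log\mu=\int f/(M+1)=O(K)$. The third term is $O(K^2\log(1+C/(Kt)))$ for $t\le1/K$, and $O(\mu^{1/2})$ afterwards, so its integral is $O(K)$. Thus $\Lambda_1>s$ implies
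\[
\int_0^\infty f\,dW\ge(M+1)I-CK .
\]
The left side is Gaussian, with mean $O(K)$ and variance at most $\sigma^2M(M+1)I$. The Gaussian tail bound gives the upper estimate.

\emph{Lower bound.} Let $t_0=1/K$, and define $T$ by $\mu(T)=1$. As $s\to\infty$, the functions $K^m\psi_m(t/K)$ converge on $[0,1]$ to the solution of
\[
y_0'=-y_M/M,\qquad y_m'=y_{m-1},\qquad y(0)=(1,0,\dots,0).
\]
This solution has $y_0\ge\frac12$ on $[0,1]$, and all $y_m(1)>0$. For $t_0\le t<\tau$ set
\[
\xi_m(t)=\log\frac{\hat\psi_m(t)}{\hat\psi_0(t_0)}+m\log\mu(t)-\Big(1-\frac1M\Big)\int_{t_0}^t\mu .
\]
For a suitable constant $C$ and large $s$, the event $\{\tau>t_0,\ |\xi(t_0)|\le C\}$ has probability at least $\frac12$. We condition on the path up to time $t_0$, within this event.

We have $\rho_m=\xi_{m-1}-\xi_m$, with indices taken modulo $M+1$. By \eqref{sde},
\[
d\xi_m=\big(\mu\eta_m+\mu c_m(e^{\rho_m}-1)+k_m\big)dt-\sigma\,dB_m ,
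\]
where the $k_m$ are constants, $\eta=(-1,\frac1M,\dots,\frac1M)$ and $c=(-\frac1M,1,\dots,1)$. Note that $\eta_mc_m=1/M$ for every $m$, and that $|\eta|^2=(M+1)/M$.

Let $\mathbb Q$ be the law on $[t_0,T]$ of the Gaussian process $d\xi=-\mu\xi\,dt+\sigma\,d\tilde B$ with the same starting point. The difference of the two drifts is $v=\mu\eta+\tilde v$, where $\tilde v_m=\mu c_m(e^{\rho_m}-1)+\mu\xi_m+k_m$. By Girsanov's theorem, applied up to exit times from compact sets, the original law restricted to $\{\tau>T\}$ has density $e^{\mathcal S}$ with respect to $\mathbb Q$, where
\[
\mathcal S=\frac1\sigma\int_{t_0}^Tv\cdot d\tilde B-\frac1{2\sigma^2}\int_{t_0}^T|v|^2dt .
\]
Under $\mathbb Q$, each $\xi_m(t)$ has mean $O(e^{-\int_{t_0}^t\mu})$. Its variance is at most $\sigma^2/(2\mu(t))$, because $\mu$ is decreasing. Since $\mu\ge1$ on $[t_0,T]$, it follows that
\begin{equation}\label{ou}
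\int_{t_0}^T\mu^2\,\Ex_{\mathbb Q}\big[|\xi|^2e^{4|\xi|}\big]dt\le C\int_{t_0}^T\big(\mu+K\mu e^{-\int_{t_0}^t\mu}\big)dt=O(K).
\end{equation}
In particular $\Ex_{\mathbb Q}\int|\tilde v|^2=O(K)$, and the stochastic integral in $\mathcal S$ has $L^2$ norm $O(K)$. For the cross term in $|v|^2$, the relation $\sum_m\rho_m=0$ gives
\[
\mu\,\eta\cdot\tilde v=\frac{\mu^2}M\sum_m(e^{\rho_m}-1-\rho_m)+\mu^2\,\eta\cdot\xi+O(\mu).
\]
The first term is controlled by \eqref{ou}. The second integrates to $\int\mu\,\eta\cdot(\sigma\,d\tilde B-d\xi)$, which has $L^1$ norm $O(K)$ after an integration by parts. Altogether
\[
\Ex_{\mathbb Q}\Big|\mathcal S+\frac{|\eta|^2I}{2\sigma^2}\Big|=O(K).
\]
By Markov's inequality, with $\mathbb Q$-probability at least $\frac12$ we have both $|\xi(T)|\le C$ and $\mathcal S\ge-|\eta|^2I/(2\sigma^2)-CK$.

On this event $se^{-T}=1/M$, and $\psi(T)/\psi_0(T)$ lies in a fixed compact subset of the open orthant. The continuous function $\cE(1/M,\cdot)$ is positive there. Indeed the diffusion is nondegenerate, so with positive probability it stays near its starting point until (ii) applies. The Markov property at time $T$ now gives the lower estimate.
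\end{proof}

\subsection{Relation to the isomonodromic system}
For $\beta=2$ the gap probability is governed by the Schlesinger equations \cite{Str}, \cite[\S\S1.2, 3.1]{WF}
\begin{equation}\label{schl}
sA'=[C+sE,A],\qquad C'=[E,A].
\end{equation}
The matrices have indices $0,\dots,M$. The matrix $A$ has rank one and trace zero, and $C$ is lower Hessenberg with superdiagonal entries $-1$. The only nonzero entry of $E$ is $E_{M0}=(-1)^{M+1}$, and $C-A$ has eigenvalues $-\nu_0,\dots,-\nu_M$.

On the other hand, with $\hbar=2/\beta$ and $p_m=\hbar\,\partial/\partial z_m$, equation \eqref{pde} reads $\hbar s\,\partial_s\cE=h\,\cE$, where
\[
h=\sum_{m=0}^M\Big(\tfrac12z_m^2p_m^2+(z_{m-1}-\nu_mz_m)p_m\Big).
\]
Homogeneity of $\cE$ is the constraint $\sum_mz_mp_m=0$. As a function of commuting variables, $h$ is the Hamiltonian of a discrete self-trapping chain. The Lax matrix used below is of the kind found for that chain in \cite{KSS}.

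\begin{proposition}
Every solution of $sz_m'=-\partial h/\partial p_m$, $sp_m'=\partial h/\partial z_m$, with $z,p\ne0$ and $\sum_mz_mp_m=0$, gives a solution of \eqref{schl} of the form just described.
\end{proposition}

\begin{proof}
Let $A=pz^T$, with diagonal, strictly lower and strictly upper parts $A_d$, $A_<$ and $A_>$. Let $T$ be upper bidiagonal, with diagonal entries $-\nu_m$ and superdiagonal entries $1$. For now let the nonzero entry of $E$ be $E_{M0}=-1$. Hamilton's equations are
\[
sp'=(T+A_d+sE)p,\qquad sz'=-(T+A_d+sE)^Tz .
\]
With $C=T+A_d+A_<$ they give $sA'=[C+sE-A_<,A]$. Take the lower triangular part, including the diagonal. The matrices $[E,A]$ and $[T+A_d,A_<]$ are lower triangular, while $[T+A_d,A_d+A_>]$ is strictly upper triangular. Hence
\[
sC'=s[E,A]+[C,A_<].
\]
Let $g$ be a unipotent lower triangular solution of $sg'=gA_<$. It commutes with $E$, so $gAg^{-1}$ and $gCg^{-1}$ satisfy \eqref{schl}. Also $C-A=T-A_>$ is triangular with diagonal entries $-\nu_m$. A final conjugation by $\diag((-1)^m)$ produces the stated signs.
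\end{proof}

Thus \eqref{pde} is a quantisation, with Planck constant $2/\beta$, of the system that governs the complex product. For $M=1$ this is the relation with Painlev\'e III observed by Rumanov \cite{Rum}.

\end{document}
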